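\documentclass[reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Span}{span}
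\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Curvature of Fermi surfaces and spreading of waves]{Curvature of Fermi surfaces and spreading of waves in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35P05, 81Q10; Secondary: 32A60, 35B40, 47B39}
\keywords{Fermi surface, Gauss curvature, periodic Schr\"odinger operators, dispersion, limiting distributions, quantum walks}

\begin{abstract}
We prove that the Fermi surfaces of a periodic Schr\"odinger operator on $\R^d$ have nonzero Gauss curvature almost everywhere, for every bounded potential, every lattice and every energy, and that the Hessians of its band functions are nondegenerate almost everywhere. The statement on Hessians also holds for periodic Jacobi operators on $\Z^d$, and for the wave equation $\rho\,\partial_t^2u=\Delta u$ with any nonconstant periodic $\rho$. In these models the rescaled position $X_t/t$ thus has an absolutely continuous limit, a dense set of states decays exactly like $t^{-d/2}$, and every state spreads over a volume of order $t^d$. For general periodic graphs and quantum walks, where degeneracy does occur, we show that the limit is a finite sum of absolutely continuous measures on rational affine subspaces.
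\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $H=-\Delta+V$ on $L^2(\R^d)$, with $V$ real, bounded and periodic. Given a unit vector $\psi$, let $X_t$ be a random vector with density $|\e^{-\ii tH}\psi|^2$. One may ask three increasingly precise questions about the spreading of this state: (a) Does it leave every compact set? (b) Does it travel a distance of order $t$? (c) Does it occupy a volume of order $t^d$, or can part of it remain concentrated on thin fronts or beams?

Floquet theory turns these into questions on the band functions $E_n(k)$. Thomas \cite{Th} showed that no band function is constant on an open set. Hence the spectrum is absolutely continuous (AC), which answers (a). It also follows that $\nabla E_n\neq0$ a.e., which gives ballistic motion \cite{AK} and answers (b). More precisely, $X_t/t$ converges in law to a measure $\mu^\psi$, obtained by pushing forward the Floquet density of $\psi$ by the group velocities $\nabla E_n$. See \cite[Theorems 5.5 and 5.9]{BS} for periodic graphs and smooth potentials, and \cite{GJS,Sa} for quantum walks.

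Question (c) is one of second order. The measures $\mu^\psi$ are all AC if and only if
\begin{equation}\label{eq:hess}
\det E_n''(k)\neq0\qquad\text{for all $n$ and a.e.\ }k,
\end{equation}
where $E_n''$ is the Hessian. At a fixed energy $\lambda$, the corresponding property is that the \emph{Fermi surface} $\bigcup_n\{k:E_n(k)=\lambda\}$ has nonzero Gauss curvature almost everywhere. Neither property follows from (a) and (b). For instance, the free wave equation has AC spectrum and is ballistic, yet its limiting distributions live on a sphere.

Nondegeneracy of this kind is what the stationary phase method requires, and it has been verified in several special situations. Much more than \eqref{eq:hess} is known for $d=1$, see \cite{Cu,DFY}. For $d\geq2$ the Hessian is nondegenerate at the bottom of the spectrum \cite{KS}, on the nonresonant set at high energy \cite{Ka}, and at the edges of the gaps for generic potentials \cite{TY}. For harmonic crystals, the analog of \eqref{eq:hess} is a standing assumption in \cite{DKS}, where it is shown to hold generically. Curvature of the Fermi surface is a hypothesis in the works \cite{Ma,Zh} on limiting absorption and radiation. It is checked in \cite{Ma} for almost constant separable potentials in the plane, at low energy. For quantum walks, limiting densities have been computed in particular families \cite{Ko,AFSS}. To our knowledge, both \eqref{eq:hess} and the curvature property were open for general periodic potentials in every dimension $d\geq2$.

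We show here that both properties always hold. No genericity or smallness is needed, and there is no restriction on the lattice, the energy or the dimension.

\subsection{Contents}
Section~\ref{sec:graphs} contains a geometric observation which is used for all the models. A hypersurface of zero curvature is ruled. If it is part of a periodic analytic set, the rulings continue to infinite lines, which wind around a torus, and this forces them to be parallel.

In Section~\ref{sec:discrete} we apply this to periodic graphs and quantum walks, and determine the structure of their limiting distributions (Theorem~\ref{thm:structure}). We then obtain \eqref{eq:hess} for all periodic Jacobi operators on $\Z^d$ (Theorem~\ref{thm:jacobi}).

The main results are in Section~\ref{sec:cont}. We treat Fermi surfaces in Theorem~\ref{thm:fermi}, deduce \eqref{eq:hess} in Theorem~\ref{thm:hess}, and turn to the wave equation in Theorem~\ref{thm:wave}. The task is to exclude cylinders from the Fermi surface. The method of Thomas works along the periods of $V$, whereas the axis of such a cylinder points along the dual lattice. For a general lattice these directions are unrelated. We connect them by studying the imaginary parts of the points of the complexified cylinder.

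Section~\ref{sec:epi} returns to dynamics and answers (c). Appendix~\ref{sec:app} proves the facts from Floquet theory that are used in the text.

We stress that our statements hold almost everywhere, and \eqref{eq:hess} cannot hold everywhere in general (Remark~\ref{rem:sharp}). So we do not obtain the everywhere positive curvature assumed in \cite{Ma}, nor an $L^1\to L^\infty$ estimate.

\section{Degenerate graphs in periodic sets}\label{sec:graphs}

Let $\Lambda$ be a discrete subgroup of $\R^{m+1}$, not necessarily of full rank. A subspace is \emph{$\Lambda$-rational} if it is spanned by vectors of $\Lambda$. Kronecker's theorem says that if $N\subset\Span\Lambda$ is a subspace, then the closure of $N+\Lambda$ contains the smallest $\Lambda$-rational subspace containing $N$.

We consider closed sets $\Sigma\subset\R^{m+1}$ with $\Sigma+\Lambda=\Sigma$ which have the following property:
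\begin{itemize}
\item[(L)] If $\Sigma$ contains a segment of positive length, then it contains the whole line through this segment, and the direction of the line belongs to $\Span\Lambda$.
\end{itemize}

\begin{proposition}\label{prop:ruled}
Let $\Sigma$ be as above. Let $f$ be real analytic on a connected open set $U\subset\R^m$, and assume that its graph is a relatively open subset of $\Sigma$. If $r$ is the maximal rank of $f''$, then
\[
R_f\coloneqq\{(a,c)\in\R^m\times\R:\ a\cdot\nabla f\equiv c\text{ on }U\}
\]
is a $\Lambda$-rational subspace of dimension $m-r$.
\end{proposition}

The existence of rulings, with which the proof begins, is classical \cite{HN}. The conclusion parallels the fact that a subvariety of an abelian or semiabelian variety with degenerate Gauss map is invariant under a subgroup of positive dimension, see \cite{GH,Ab}.

\begin{proof}
If $(a,c)\in R_f$, then $f''a\equiv0$ and $c$ is determined by $a$. So $\dim R_f\leq m-r$.

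Let $U_r$ be the open set where $f''$ has rank $r$. Fix $k\in U_r$ and put $v=\nabla f(k)$. By the constant rank theorem, $k$ has a neighborhood $O$ such that $M=\nabla f(O)$ is a submanifold of dimension $r$, and $Z=O\cap(\nabla f)^{-1}(v)$ is a connected submanifold of dimension $m-r$. Since $f''$ is symmetric, we have for any $k'\in Z$,
\[
T_{k'}Z=\ker f''(k')=(\operatorname{ran}f''(k'))^\perp=(T_vM)^\perp\eqqcolon K.
\]
This does not depend on $k'$, so $Z$ is an open part of $k+K$. Hence $f(k+a)=f(k)+a\cdot v$ for small $a\in K$.

Let $p=(k,f(k))$ and $N=\{(a,a\cdot v):a\in K\}$. By (L), $p+N\subset\Sigma$ and $N\subset\Span\Lambda$. As $\Sigma$ is closed and periodic, Kronecker's theorem gives $p+R(k)\subset\Sigma$ for some $\Lambda$-rational subspace $R(k)\supset N$. But $\Sigma$ coincides with the graph of $f$ near $p$. So $R(k)$ is tangent to this graph:
\[
a\cdot\nabla f(k)=c\qquad\text{for all }(a,c)\in R(k).
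\]
There are only countably many $\Lambda$-rational subspaces. Hence there is one of them, say $R$, such that $\{k\in U_r:R(k)=R\}$ is not a null set. For $(a,c)\in R$, the analytic function $a\cdot\nabla f-c$ vanishes on this set, and thus on $U$. So $R\subset R_f$. Since $\dim R\geq m-r$, we get $R=R_f$.
\end{proof}

\begin{corollary}\label{cor:push}
In the same setting, let $\Pi_f\coloneqq\{v\in\R^m:a\cdot v=c\text{ for all }(a,c)\in R_f\}$. Then $\dim\Pi_f=r$, and $\nabla f$ maps every AC measure on $U$ to a measure which is AC with respect to the Lebesgue measure of $\Pi_f$.
\end{corollary}

If $r=0$, the Lebesgue measure of $\Pi_f$ is understood to be a Dirac mass.

\begin{proof}
The affine space $\Pi_f$ contains $\nabla f(U)$ and is given by $m-r$ independent equations. So $\nabla f\colon U_r\to\Pi_f$ is a submersion, and preimages of null sets are null. By analyticity, $U\setminus U_r$ is null as well.
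\end{proof}

\section{Periodic graphs and quantum walks}\label{sec:discrete}

\subsection{General case}\label{subsec:general}
Consider on $\ell^2(\Z^d;\C^\nu)$ an operator $A$ of finite range, with symbol $A(k)$:
\[
(A\psi)(n)=\sum_{j\in\Z^d}A_j\psi(n+j),\qquad A(k)=\sum_{j\in\Z^d}A_j\e^{\ii j\cdot k},
\]
where finitely many of the $\nu\times\nu$ matrices $A_j$ are nonzero. We allow two situations.
\begin{itemize}
\item $A$ is self-adjoint. This covers Schr\"odinger operators on locally finite periodic graphs with $\nu$ vertices per cell. We put $\psi_t=\e^{-\ii tA}\psi$ and $\zeta(\omega)=\omega$.
\item $A$ is unitary, that is, a quantum walk. We put $\psi_t=A^t\psi$ for $t\in\Z$, and $\zeta(\omega)=\e^{-\ii\omega}$.
\end{itemize}
For $\norm{\psi}=1$, let $X_t$ have the distribution $|\psi_t(n)|^2$. Define
\[
\Sigma\coloneqq\{(k,\omega)\in\R^{d+1}:\det(\zeta(\omega)-A(k))=0\}.
\]
A \emph{sheet} is a real analytic function $\omega$ on an open ball $U\subset(0,2\pi)^d$, such that the graph of $\omega$ is a relatively open subset of $\Sigma$ and the corresponding eigenprojection $P(k)$ is real analytic. By Lemma~\ref{lem:sheets}, countably many sheets $(U_j,\omega_j,P_j)$ give the spectral decomposition of $A(k)$ for a.e.\ $k$. By Lemma~\ref{lem:limit}, $X_t/t$ converges in law to the measure
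\begin{equation}\label{eq:mu}
\mu^\psi(B)=\sum_j\int_{U_j}\mathbf{1}_B(\nabla\omega_j(k))\,\norm{P_j(k)\hat\psi(k)}^2\,\dd k,
\end{equation}
where $\hat\psi(k)=(2\pi)^{-d/2}\sum_n\e^{-\ii n\cdot k}\psi(n)$.

\begin{theorem}\label{thm:structure}
There are affine subspaces $\Pi_1,\dots,\Pi_N$ of $\R^d$, with $N\leq\nu$, which depend only on $A$ and are defined by equations with integer coefficients, such that for every unit vector $\psi$,
\[
\mu^\psi=\mu_1+\dots+\mu_N,
\]
where $\mu_i$ is AC with respect to the Lebesgue measure of $\Pi_i$. If $A$ is self-adjoint, each $\Pi_i$ contains the origin.
\end{theorem}

In particular, $\mu^\psi$ never has a part of Cantor type, or a part with a density on a strictly curved hypersurface.

\begin{proof}
The restriction of $\det(\zeta(\omega)-A(k))$ to a line is analytic, so it vanishes identically if it vanishes on a segment. In the unitary case, (L) thus holds with $\Lambda=(2\pi\Z)^{d+1}$. In the self-adjoint case we have $|\omega|\leq\norm{A}$ on $\Sigma$. Lines in $\Sigma$ are then horizontal, and (L) holds with $\Lambda=(2\pi\Z)^d\times\{0\}$. In view of \eqref{eq:mu}, Proposition~\ref{prop:ruled} and Corollary~\ref{cor:push}, it remains to show that $R_\omega$ takes at most $\nu$ values as $\omega$ runs over the sheets.

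The polynomial $\det(\zeta-\sum_jA_jz^j)$ belongs to $\mathcal{R}=\C[z_1^{\pm1},\dots,z_d^{\pm1}][\zeta]$ and is monic of degree $\nu$ in $\zeta$. So it is a product of at most $\nu$ irreducible factors, each monic of positive degree. Given a sheet $\omega$, by analyticity one of these factors, say $Q$, vanishes on
\[
S=\{(\e^{\ii k_1},\dots,\e^{\ii k_d},\zeta(\omega(k))):k\in U\}.
\]
Any $G\in\mathcal{R}$ which vanishes on $S$ is divisible by $Q$. Indeed, otherwise $G$ and $Q$ are coprime in $\C(z)[\zeta]$ by Gauss's lemma. The ideal $(G,Q)$ then contains a nonzero Laurent polynomial in $z$ alone, and this cannot vanish on an open subset of the unit torus. In particular, $\partial_\zeta Q$ does not vanish identically on $S$.

Put $\kappa=1$ in the self-adjoint case and $\kappa=-\ii\zeta$ in the unitary case, and let
\begin{equation}\label{eq:G}
G_{a,c}\coloneqq\ii\sum_{l=1}^da_lz_l\,\partial_{z_l}Q+c\,\kappa\,\partial_\zeta Q.
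\end{equation}
Differentiating the identity $Q|_S=0$ in the direction $a$, we find that $G_{a,c}=(c-a\cdot\nabla\omega)\kappa\,\partial_\zeta Q$ on $S$. Therefore
\begin{equation}\label{eq:divides}
(a,c)\in R_\omega\iff Q\text{ divides }G_{a,c}.
\end{equation}
So $R_\omega$ depends only on $Q$.
\end{proof}

\begin{example}[degenerate subspaces]
A flat band contributes $\Pi=\{0\}$. Next, take $d=2$ and let $A$ be the tensor product of the right shift in the first coordinate with the Hadamard walk in the second. Then every $\mu^\psi$ has a density on the line $\{v_1=1\}$. So subspaces of lower dimension do occur, and for quantum walks they may miss the origin.
\end{example}

\subsection{Jacobi operators}
We now consider on $\ell^2(\Z^d)$ the operator
\[
(H\psi)(n)=\sum_{l=1}^d\Bigl(\alpha_l(n)\psi(n+e_l)+\overline{\alpha_l(n-e_l)}\,\psi(n-e_l)\Bigr)+V(n)\psi(n),
\]
where $V$ is real, the $\alpha_l$ are complex and nowhere zero, and all coefficients are $(p\Z)^d$-periodic. Grouping the sites into cubes of side $p$ brings $H$ to the previous form, with $\nu=p^d$. This only changes the position by a factor $p$ and a bounded error.

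\begin{theorem}\label{thm:jacobi}
Every sheet of $H$ satisfies $\det\omega''\neq0$ a.e. Hence $\mu^\psi$ is AC on $\R^d$ for every unit vector $\psi$.
\end{theorem}

\begin{proof}
For $k\in\C^d$, the symbol $A(k)$ is similar to $J(k/p)$, where
\[
J(\theta)=\sum_{l=1}^d\bigl(\e^{\ii\theta_l}T_l+\e^{-\ii\theta_l}T_l^*\bigr)+V,\qquad(T_lu)(n)=\alpha_l(n)u(n+e_l),
\]
acts on $\ell^2(\Z^d/p\Z^d)$. Each $T_l$ is invertible.

Suppose $\det\omega''\equiv0$ on a sheet. Proposition~\ref{prop:ruled} gives $b\neq0$ with $(b,0)\in R_\omega$. After relabeling and scaling, $b_1=\max_l|b_l|=1$. As $Q$ is monic, the polynomial $G_{b,0}$ in \eqref{eq:G} has lower degree in $\zeta$ than $Q$. So $G_{b,0}=0$ by \eqref{eq:divides}. This means that $Q(\e^{\ii(k+sb)},\zeta)$ does not depend on $s\in\C$, for any $k\in\C^d$ and $\zeta\in\C$.

For $\sigma,\tau\geq0$ we have
\[
\norm{J(-\ii\sigma e_1-\ii\tau b)-\e^{\sigma+\tau}T_1}\leq C\e^\tau,
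\]
with $C$ independent of $\sigma$ and $\tau$. Fix $\sigma$ with $\e^\sigma\geq(C+1)\norm{T_1^{-1}}$. Then all eigenvalues of $J(-\ii\sigma e_1-\ii\tau b)$ have modulus at least $\e^\tau$. On the other hand, a root of $Q(\e^{\ii k},\cdot)$ at $k=-\ii p\sigma e_1$ is such an eigenvalue for every $\tau$. This is a contradiction. So the analytic function $\det\omega''$ is nonzero a.e., and we conclude by \eqref{eq:mu} and Corollary~\ref{cor:push}.
\end{proof}

\section{Periodic media in Euclidean space}\label{sec:cont}

\subsection{Preliminaries}
Let $\Gamma\subset\R^d$ be a lattice of full rank and $\T=\R^d/\Gamma$. Let $\Gamma^*=\{n:n\cdot\gamma\in2\pi\Z\text{ for all }\gamma\in\Gamma\}$ be the dual lattice. We write $D=-\ii\nabla$ and $(D+k)^2=\sum_l(D_l+k_l)^2$, also for complex $k$. Given $q\in L^\infty(\T)$, define the \emph{Fermi variety}
\[
F(q)\coloneqq\{k\in\C^d:\ (D+k)^2u+qu=0\text{ for some nonzero }u\in H^2(\T)\}.
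\]
It is $\Gamma^*$-periodic. The Fermi surface of $-\Delta+V$ at energy $\lambda$ is $F(V-\lambda)\cap\R^d$. We refer to \cite{Ku} for background.

We have $((D+k)^2+q)(1-\Delta)^{-1}=I+K(k)$, where
\[
K(k)=(2k\cdot D+k\cdot k+q-1)(1-\Delta)^{-1}
\]
is a polynomial in $k$ with coefficients in the Schatten class $\mathfrak{S}_{d+1}$. The regularized determinant $\det_{d+1}(I+K)$ is holomorphic on this class and vanishes exactly when $I+K$ is not invertible \cite[Chapter 9]{Si}. So $F(q)$ is the zero set of an entire function $g_q(k)$. If $q$ depends polynomially on a parameter, then $g_q(k)$ is jointly entire.

The next lemma is the estimate of Thomas \cite{Th}, with some room left around the direction of complexification. It shows in particular that $g_q\not\equiv0$.

\begin{lemma}\label{lem:thomas}
There is $t_0>0$, depending only on $\Gamma$ and $\norm{q}_\infty$, with the following property. Let $\gamma\in\Gamma\setminus\{0\}$, $t\geq t_0$ and $x,y\in\R^d$. If $x\cdot\gamma=\pi$ and $|y-t\gamma|\leq\frac1{4|\gamma|}$, then $x+\ii y\notin F(q)$.
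\end{lemma}

\begin{proof}
In the Fourier basis, $(D+x+\ii y)^2$ is diagonal, with entries
\[
p_n=|\xi|^2-|y|^2+2\ii\,\xi\cdot y,\qquad\xi=n+x,\quad n\in\Gamma^*.
\]
By a Neumann series, it suffices to show that $\inf_n|p_n|>\norm{q}_\infty$. Since $|\gamma|$ is bounded below, we have $\frac12t|\gamma|\leq|y|\leq\frac32t|\gamma|$ if $t_0$ is large. If $|\xi|\geq2|y|$, then $\Re p_n\geq\frac34t^2|\gamma|^2$. Otherwise $|\xi|\leq3t|\gamma|$, and since $\xi\cdot\gamma\in\pi+2\pi\Z$,
\[
|\Im p_n|\geq2t|\xi\cdot\gamma|-2|\xi|\,|y-t\gamma|\geq2\pi t-\tfrac32t.
\]
The claim follows on increasing $t_0$.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $d\geq2$, let $k_0\in\R^d$ and let $L\subset\R^d$ be a subspace of dimension $d-1$. Then $k_0+L+\ii L\not\subset F(q)$.
\end{lemma}

\begin{proof}
Let $e$ be a unit normal to $L$, and suppose first that $d\geq3$. By Minkowski's convex body theorem, there is $C$ such that for each $R>0$ we can find a nonzero $\gamma=\gamma'+\beta e\in\Gamma$ with
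\[
\gamma'\in L,\qquad|\gamma'|\leq R,\qquad|\beta|\leq CR^{1-d}.
\]
For large $R$ we have $\gamma'\neq0$ and $|\gamma|\leq2R$, and $y=t_0\gamma'\in L$ satisfies
\[
|y-t_0\gamma|\leq Ct_0R^{1-d}\leq\frac1{8R}\leq\frac1{4|\gamma|}.
\]
As $\gamma'\cdot\gamma\neq0$, there is $x\in k_0+L$ with $x\cdot\gamma=\pi$. By Lemma~\ref{lem:thomas}, $x+\ii y\notin F(q)$.

Now let $d=2$ and $L=\R a$ with $|a|=1$. For $s\in\C$, the diagonal entries of $(D+k_0+sa)^2$ are
\[
(s-z_n)(s-\overline{z_n}),\qquad z_n=-(n+k_0)\cdot a+\ii\,(n+k_0)\cdot e,\quad n\in\Gamma^*.
\]
The points $z_n$ and $\overline{z_n}$ form two translated lattices in $\C$. If $c>0$ is small, a comparison of areas shows that the discs of radius $c$ around them do not cover any half-plane. So there is $s$ outside all these discs with $c\Im s>\norm{q}_\infty$. For each $n$, one of $z_n,\overline{z_n}$ lies in the closed lower half-plane. Hence all the entries have modulus at least $c\Im s$, and $k_0+sa\notin F(q)$.
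\end{proof}

We also need a lemma on complex hypersurfaces, which does not involve periodicity. Recall from \cite{Ch,Ra} that a closed analytic hypersurface $Y\subset\C^d$ is the zero set of an entire function, and that $\C^d\setminus Y$ is connected and pseudoconvex. If $Y$ is irreducible, we have the \emph{identity principle}: an analytic subset of $\C^d$ which contains a nonempty open part of $Y$ contains $Y$. Finally, if $\mathcal{O}\subset\C^d$ is pseudoconvex and $w\neq0$, and if
\begin{equation}\label{eq:delta}
\delta(k)\coloneqq\sup\{r>0:\ k+sw\in\mathcal{O}\text{ for all }s\in\C,\ |s|<r\}\in(0,\infty],
\end{equation}
then $-\log\delta$ is plurisubharmonic on $\mathcal{O}$, the constant $-\infty$ being allowed \cite[Chapter II, \S5]{Ra}.

We write $\Im Y=\{\Im k:k\in Y\}\subset\R^d$.

\begin{lemma}\label{lem:reflection}
Let $d\geq2$ and let $Y\subset\C^d$ be an irreducible closed analytic hypersurface. Let $w\in\R^d$ satisfy $Y+\C w\neq Y$. Suppose that a line $y+\R w\subset\R^d$ does not meet the interior of $\Im Y$. Then there is $y_*\in y+\R w$ such that $Y$ is invariant under the reflection $k\mapsto\overline{k}+2\ii y_*$.
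\end{lemma}

The set $\Im Y$ is an analog of the amoeba of an algebraic hypersurface \cite{GKZ}. For algebraic curves, the link between degeneracy of the amoeba map and reality appears in \cite{Mi}.

\begin{proof}
We first find a point of $Y$ above the line. Take $\mathcal{O}=\C^d\setminus Y$ in \eqref{eq:delta}. Since $Y+\C w\neq Y$, the function $\delta$ is finite somewhere. The set $\mathcal{O}\cap(\R^d+\ii y)$ is open in $\R^d+\ii y$. It is nonempty, because a nonzero entire function cannot vanish on $\R^d+\ii y$. Now a segment is not polar in $\C$. Arguing one variable at a time, we see that a plurisubharmonic function which is $-\infty$ on a small cube of $\R^d+\ii y$ is $-\infty$ on a polydisc, and hence on the connected set $\mathcal{O}$. So there is $k\in\mathcal{O}$ with $\Im k=y$ and $\delta(k)<\infty$. The complex line $k+\C w$ is not contained in $Y$, but it meets $Y$ at some point $k_*$. We put $y_*=\Im k_*\in y+\R w$.

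After a translation by $-k_*$ and a real linear change of coordinates, we may assume that $k_*=0$ and $w=e_d$. We must then show that $Y$ is invariant under complex conjugation. By the Weierstrass preparation theorem, in a polydisc $\mathbb{D}'\times\mathbb{D}$ centered at $0$, the set $Y$ is given by $W(z',z_d)=0$. Here $W$ is a monic polynomial in $z_d$ whose coefficients are holomorphic in $z'\in\mathbb{D}'$. All its roots lie in $\mathbb{D}$, and they all vanish for $z'=0$.

Suppose that $W(x',\cdot)$ has a nonreal root for some real $x'\in\mathbb{D}'$. We may assume that this root is in the upper half-plane, the other case being symmetric. Let $h(z')$ be the largest imaginary part of a root of $W(z',\cdot)$. Then $h$ is continuous, $h(0)=0$, and $h(x')=3\eta$ for some $\eta>0$. For all small $y'\in\R^{d-1}$ we have $h(\ii y')<\eta$ and $h(x'+\ii y')>2\eta$. So $h$ takes every value of $[\eta,2\eta]$ on the segment from $\ii y'$ to $x'+\ii y'$. This gives $\{y'\}\times[\eta,2\eta]\subset\Im Y$. Hence $\frac32\eta\,e_d$ is an interior point of $\Im Y$, contrary to the hypothesis.

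Thus $W(x',\cdot)$ has real roots, and so real coefficients, for all real $x'\in\mathbb{D}'$. It follows that $W(\overline z)=\overline{W(z)}$. So $Y$ coincides with its complex conjugate near $0$, and the identity principle completes the proof.
\end{proof}

\subsection{Fermi surfaces}
By Gauss curvature we mean the product of the $d-1$ principal curvatures.

\begin{theorem}\label{thm:fermi}
Let $d\geq2$ and $q\in L^\infty(\T)$. If $S\subset F(q)\cap\R^d$ is a real analytic hypersurface of $\R^d$, not necessarily closed, then the Gauss curvature of $S$ is nonzero almost everywhere on $S$.
\end{theorem}

The set $F(q)\cap\R^d$ is a locally finite union of real analytic submanifolds of dimension at most $d-1$. So the theorem describes almost every point of the Fermi surface, for the $(d-1)$-dimensional measure. Note that critical energies and band crossings are allowed.

\begin{proof}
The curvature is analytic, so it suffices to show that it cannot vanish on an open part of $S$. Suppose it does. In Step~1 we find a complex cylinder $Y\subset F(q)$. In Step~2 we produce many lines which avoid the interior of $\Im Y$. In Step~3 the resulting reflections force $Y$ to be a hyperplane.

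\step{1} After rotating the coordinates and shrinking $S$, we may write $S$ as a graph $k_d=f(k')$, with $f$ analytic and $\det f''\equiv0$. Extend $f$ to a complex neighborhood. Since $g_q\not\equiv0$, we have locally
\[
g_q(k)=(k_d-f(k'))^m\,g_1(k),
\]
where $m\geq1$ and $g_1$ is holomorphic and not identically zero on $S$. Choose $k_0\in S$ with $g_1(k_0)\neq0$. Near $k_0$, the variety $F(q)$ coincides with the complex graph $S^{\C}=\{k_d=f(k')\}$.

The set $\Sigma=F(q)\cap\R^d$ satisfies (L) with $\Lambda=\Gamma^*$, because $g_q$ is entire. So Proposition~\ref{prop:ruled} applies near $k_0$, and gives a nonzero real vector $b=(a,c)$ with $a\cdot\nabla f\equiv c$. This identity extends to complex $k'$. Hence $k+sb\in S^{\C}$ for $k\in S^{\C}$ near $k_0$ and small $s\in\C$.

Let $Y$ be the irreducible component of $F(q)$ through the smooth point $k_0$. By the identity principle, $Y+sb\subset Y$ for small $s\in\C$, and then for all $s$ by iteration. So the subspace
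\[
L\coloneqq\{v\in\R^d:\ Y+\C v=Y\}
\]
is nonzero. It is not $\R^d$, since $Y\neq\C^d$.

\step{2} Let $\Gamma'=\Gamma\setminus L^\perp$. We claim that
\begin{equation}\label{eq:avoid}
\Im Y\cap(t\Gamma'+L)=\emptyset\qquad\text{for all }t\geq t_0.
\end{equation}
Otherwise, as $Y$ is invariant under $\ii L$, it contains a point $x+\ii t\gamma$ with $\gamma\in\Gamma'$. As $Y$ is invariant under $L$ and $\gamma\notin L^\perp$, we can arrange that $x\cdot\gamma=\pi$. This contradicts Lemma~\ref{lem:thomas}.

Since $k_0$ is real, we have $0\in\Im Y$. So \eqref{eq:avoid} implies that $L\cap\Gamma=\{0\}$. Let $\varpi$ be the orthogonal projection onto $L^\perp$. Then $\varpi(\Gamma)$ is isomorphic to $\Z^d$ and lies in a space of dimension less than $d$, so it is not discrete. Its closure $G$ is a closed subgroup of $L^\perp$ which is not discrete. Thus $G$ contains a line $\R w$, with $0\neq w\in L^\perp$.

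Now $\varpi(\Gamma)=\varpi(\Gamma')\cup(\Gamma\cap L^\perp)$. The second set is locally finite and $G$ has no isolated points, so $\varpi(\Gamma')$ is dense in $G$. The closure of $t\Gamma'+L$ is therefore $tG+L$, which contains $t\Gamma+\R w$. We deduce from \eqref{eq:avoid} that
\begin{equation}\label{eq:lines}
(t\gamma+\R w)\cap\operatorname{int}(\Im Y)=\emptyset\qquad\text{for all }\gamma\in\Gamma\text{ and }t\geq t_0.
\end{equation}

\step{3} Fix $\gamma\in\Gamma$. Since $w\notin L$, we may apply Lemma~\ref{lem:reflection} to the lines in \eqref{eq:lines}. For each $t\geq t_0$, we obtain $y_t\in t\gamma+\R w$ such that $Y$ is invariant under $k\mapsto\overline k+2\ii y_t$. The composition of two of these reflections is the translation by $2\ii(y_t-y_{t'})$. So all the differences $y_t-y_{t'}$ belong to the closed subgroup
\[
K\coloneqq\{v\in\R^d:\ Y+2\ii v=Y\}.
\]
The identity component $K_0$ of $K$ is a subspace, and $K/K_0$ is countable. If $v\in K_0$ and $k\in Y$, then $k+sv\in Y$ for all imaginary $s$, and hence for all $s\in\C$ by analyticity. So $K_0\subset L$.

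As there are uncountably many $t\geq t_0$, we can find $t\neq t'$ with $y_t-y_{t'}\in K_0\subset L$. This gives $\gamma\in L+\R w$. But $\gamma\in\Gamma$ was arbitrary, so $L+\R w=\R^d$ and $\dim L=d-1$. Since $k_0+L+\ii L\subset Y\subset F(q)$, this contradicts Lemma~\ref{lem:plane}.
\end{proof}

\begin{remark}
For a cubic lattice, Steps 2 and 3 are not needed. The vector $b$ of Step~1 can be taken in $\Gamma^*$. It is then parallel to a period, and Lemma~\ref{lem:thomas} excludes the line $k_0+\C b$ at once.
\end{remark}

\begin{example}[the square lattice]
The theorem has no exact discrete counterpart. For the adjacency matrix of $\Z^2$, the Fermi surface at energy zero is $\{\cos k_1+\cos k_2=0\}$, which is a union of straight lines.
\end{example}

\subsection{Band functions}\label{subsec:bands}
To cover the wave equation as well, we allow a density. Let $V,\rho\in L^\infty(\T)$ be real, with $\operatorname{ess\,inf}\rho>0$. The operator
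\[
H=\rho^{-1}(-\Delta+V)
\]
is self-adjoint on $L^2(\R^d,\rho\,\dd x)$, with fibers $H(k)=\rho^{-1}((D+k)^2+V)$ on $L^2(\T,\rho\,\dd x)$. Let $\mathcal{B}$ be the open parallelepiped spanned by a basis of $\Gamma^*$. We define sheets $(U,E,P)$ as in Section~\ref{subsec:general}, now with $U\subset\mathcal{B}$ and
\[
\Sigma=\{(k,\lambda)\in\R^{d+1}:\lambda\in\sigma(H(k))\}=\{(k,\lambda)\in\R^{d+1}:g_{V-\lambda\rho}(k)=0\}.
\]

\begin{theorem}\label{thm:hess}
Let $d\geq1$. Every sheet of $H$ satisfies $\det E''\neq0$ a.e. In particular, \eqref{eq:hess} holds for every real bounded periodic potential.
\end{theorem}

\begin{proof}
By analyticity, a segment in $\Sigma$ extends to a line in $\Sigma$. As $\lambda\geq-\norm{V/\rho}_\infty$ on $\Sigma$, this line is horizontal. So (L) holds with $\Lambda=\Gamma^*\times\{0\}$.

Suppose $\det E''\equiv0$. Proposition~\ref{prop:ruled} gives $b\neq0$ with $b\cdot\nabla E\equiv0$. The function $E$ is not constant, because $g_{V-\lambda\rho}\not\equiv0$ for each $\lambda$. This is already a contradiction if $d=1$. If $d\geq2$, consider the level set $S=\{E=\lambda\}$ near a point where $\nabla E\neq0$. It is a real analytic hypersurface contained in $F(V-\lambda\rho)$. The vector $b$ is tangent to $S$, and the normal $\nabla E$ is constant along $b$. So the Gauss curvature of $S$ vanishes identically, which contradicts Theorem~\ref{thm:fermi}.

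The last assertion follows from Lemma~\ref{lem:sheets}.
\end{proof}

\begin{remark}\label{rem:sharp}
The exceptional null set cannot be removed. If a band function $E$ is a simple eigenvalue for all $k$, then it is smooth and periodic. At a maximum of $|\nabla E|^2$ we have $E''\nabla E=0$ and $\nabla E\neq0$, so the Hessian is degenerate there. This was noted for harmonic crystals in \cite{DKS}.
\end{remark}

\subsection{The wave equation}
Let now $V=0$ and consider
\begin{equation}\label{eq:wave}
\rho(x)\,\partial_t^2u=\Delta u.
\end{equation}
The fiber $H(k)$ is nonnegative, and it has a kernel only for $k\in\Gamma^*$. So $E>0$ on every sheet, and the dispersion relation $\omega=\sqrt E$ is analytic. If $\rho$ is constant, then $\omega=\rho^{-1/2}|k+n|$ for some $n\in\Gamma^*$, and $\det\omega''\equiv0$. It turns out that this is the only degenerate case.

\begin{theorem}\label{thm:wave}
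If $\rho$ is not a.e.\ constant, then $\det\omega''\neq0$ a.e.\ on every sheet.
\end{theorem}

\begin{proof}
We now use the set $\widetilde\Sigma=\{(k,\omega)\in\R^{d+1}:\omega^2\in\sigma(H(k))\}$. As before, segments in $\widetilde\Sigma$ extend to lines. We claim that these lines are horizontal.

If not, there are $k_1,a\in\R^d$ such that $s^2\in\sigma(H(k_1+sa))$ for all $s\in\R$. Taking $s=0$ gives $k_1\in\Gamma^*$, so we may assume $k_1=0$. Choose $u_s$, normalized in $L^2(\T)$, with
\begin{equation}\label{eq:us}
(D+sa)^2u_s=s^2\rho u_s\qquad\text{and}\qquad\int_\T u_s\geq0.
\end{equation}
Then $\norm{(D+sa)u_s}=O(|s|)$, and so $\norm{Du_s}\to0$ as $s\to0$. By the Poincar\'e inequality, $u_s$ tends to a positive constant in $L^2(\T)$. Integrating \eqref{eq:us} for $s\neq0$ gives $|a|^2\int u_s=\int\rho u_s$. In the limit we get $|a|^2=\langle\rho\rangle$, the mean value of $\rho$.

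The eigenvalue $0$ of $H(0)$ is simple. By continuity of the eigenvalues, $s^2$ is the lowest eigenvalue of $H(sa)$ for small $s\neq0$. But the Rayleigh quotient of the constant function is $s^2|a|^2/\langle\rho\rangle=s^2$. So the constant function is an eigenfunction, that is, $s^2|a|^2=s^2\rho$ a.e. This contradicts the hypothesis and proves the claim.

Thus $\widetilde\Sigma$ satisfies (L) with $\Lambda=\Gamma^*\times\{0\}$. If $\det\omega''\equiv0$ on a sheet, Proposition~\ref{prop:ruled} gives $b\neq0$ with $b\cdot\nabla\omega\equiv0$. Then $b\cdot\nabla E\equiv0$ and $E''b\equiv0$, which contradicts Theorem~\ref{thm:hess}.
\end{proof}

\section{Epilogue: how waves fill space}\label{sec:epi}

We can now answer question (c) of the introduction. In this section $\psi_t=\e^{-\ii t\Omega}\psi$, where $\Omega$ is one of the following operators:
\begin{itemize}
\item $\Omega=-\Delta+V$, with $V$ real, bounded and periodic. Here $\rho=1$ and $\omega=E$.
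\item $\Omega=(-\rho^{-1}\Delta)^{1/2}$, with $\rho$ as in Theorem~\ref{thm:wave}. Here $\omega=\sqrt E$.
\end{itemize}
For a unit vector $\psi\in L^2(\R^d,\rho\,\dd x)$, let $X_t$ have the density $|\psi_t|^2\rho$. We write $|B|$ for the volume of a Borel set $B$.

\begin{theorem}\label{thm:dyn}
In both cases the following holds.
\begin{enumerate}
\item[(i)] For every unit vector $\psi$, the limiting distribution of $X_t/t$ is AC on $\R^d$.
\item[(ii)] There is a dense subspace $\mathcal{D}$ such that $\norm{\psi_t}_\infty\asymp t^{-d/2}$ as $t\to+\infty$, for every nonzero $\psi\in\mathcal{D}$.
\item[(iii)] For every $\psi\in L^2(\R^d)$,
\[
\lim_{\varepsilon\downarrow0}\ \sup_{t\geq1}\ \sup_{|B|\leq\varepsilon t^d}\ \int_B|\psi_t|^2\rho\,\dd x=0.
\]
\end{enumerate}
\end{theorem}

The sets $B$ in (iii) are arbitrary and may depend on $t$. So (iii) also excludes concentration on microscopic scales, which the limit in (i) would not detect.

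\begin{proof}
The limit is given by \eqref{eq:mu}, see Lemma~\ref{lem:limit}. By Theorems~\ref{thm:hess} and \ref{thm:wave}, the open set $U_j'=\{k\in U_j:\det\omega_j''(k)\neq0\}$ has full measure in $U_j$. Since $\nabla\omega_j$ is a local diffeomorphism on $U_j'$, we get (i).

Let $\mathcal{D}$ be the span of the wave packets \eqref{eq:packet} with $\chi\in C_c^\infty(U_j')$. It is dense by Lemma~\ref{lem:packets}. For such a packet,
\[
\psi_t(x)=|\mathcal{B}|^{-1/2}\int\e^{\ii(k\cdot x-t\omega_j(k))}u(k,x)\,\dd k,
\]
and $\nabla\psi_t$ has the same form, with $(\ii k+\nabla_x)u$ in place of $u$. We use the stationary phase estimate in the following form \cite[Chapter VIII, \S\S2--3]{St}. If a smooth hypersurface of dimension $m$ has nonzero Gauss curvature, then the Fourier transform of a smooth density with support in a fixed compact part of it is $O(|\xi|^{-m/2})$, with a constant controlled by finitely many derivatives of the density. We apply this to the graph of $\omega_j$, at $\xi=(x,-t)$. By Lemma~\ref{lem:packets}, the $k$-derivatives of both amplitudes are bounded uniformly in $x$. Hence
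\begin{equation}\label{eq:decay}
\norm{\psi_t}_\infty+\norm{\nabla\psi_t}_\infty\leq C_\psi|t|^{-d/2}\qquad\text{for }\psi\in\mathcal{D},\ |t|\geq1.
\end{equation}
Conversely, since $X_t/t$ converges in law, at least half of the mass lies in a ball of radius $O(t)$ for large $t$. This gives the lower bound in (ii).

Finally, let $\psi$ be arbitrary, let $\varphi\in\mathcal{D}$ and let $|B|\leq\varepsilon t^d$. By unitarity and \eqref{eq:decay},
\[
\norm{\mathbf{1}_B\psi_t}\leq\norm{\psi-\varphi}+C_\varphi\norm{\rho}_\infty^{1/2}\varepsilon^{1/2}.
\]
Letting $\varepsilon\downarrow0$ and then $\varphi\to\psi$ proves (iii).
\end{proof}

\begin{remark}
By Theorem~\ref{thm:jacobi}, the same proof gives (i)--(iii) for periodic Jacobi operators on $\Z^d$. In this case $|B|$ is the number of points of $B$.
\end{remark}

In a homogeneous medium, the energy of a wave concentrates near the sphere $|x|=\rho^{-1/2}t$, in a shell of volume $o(t^d)$. In any other medium of the form \eqref{eq:wave}, no fraction of the energy can do so.

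\begin{corollary}
Let $\rho$ be nonconstant, and let $u$ solve \eqref{eq:wave} with initial data in $H^1(\R^d)\times L^2(\R^d)$. If $|B_t|=o(t^d)$, then
\[
\lim_{t\to+\infty}\int_{B_t}\bigl(\rho|\partial_tu|^2+|\nabla u|^2\bigr)\dd x=0.
\]
\end{corollary}

\begin{proof}
The conserved energy is $\norm{\partial_tu}^2+\norm{\Omega u}^2$, with norms in $L^2(\rho\,\dd x)$. Each $\omega_j$ is smooth and positive, so $\Omega\mathcal{D}=\mathcal{D}$. Hence $\mathcal{D}\times\mathcal{D}$ is dense for the energy norm, and it suffices to consider data in this space. Then $u=\e^{-\ii t\Omega}\varphi_++\e^{\ii t\Omega}\varphi_-$ with $\varphi_\pm\in\mathcal{D}$. By \eqref{eq:decay}, the energy density is $O(t^{-d})$ uniformly in $x$.
\end{proof}

We end with a consequence at fixed energy. The rate below is that of spherical waves for the free Helmholtz equation.

\begin{corollary}
Let $d\geq2$, and let $\lambda$ be any interior point of a spectral band of $-\Delta+V$. Then $(-\Delta+V)\phi=\lambda\phi$ has a nonzero solution with $|\phi(x)|\leq C(1+|x|)^{-(d-1)/2}$.
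\end{corollary}

\begin{proof}
For such $\lambda$, the Fermi surface contains a piece of hypersurface \cite[Lemma 10]{KV}. Being a real analytic set, it then contains an analytic hypersurface $S$. By Theorem~\ref{thm:fermi} we may shrink $S$ so that its curvature is nowhere zero, and so that it injects into $\R^d/\Gamma^*$. Choose $k_0\in S$ where the multiplicity of the eigenvalue $\lambda$ is minimal. For $k\in S$ near $k_0$, the eigenprojection $P(k)$ of $\lambda$ equals the Riesz projection of a small fixed circle around $\lambda$, by comparison of ranks. So it is analytic on $S$ near $k_0$.

Take $f$ with $P(k_0)f\neq0$, and a smooth cutoff $\chi$ near $k_0$ with $\chi(k_0)=1$. Then
\[
\phi(x)=\int_S\e^{\ii k\cdot x}\chi(k)(P(k)f)(x)\,\dd S(k)
\]
solves the equation. The amplitude is smooth in $k$ with values in $C^1(\T)$, by the proof of Lemma~\ref{lem:packets}. So the stationary phase estimate gives the decay. For fixed $x$, the numbers $\phi(x+\gamma)$, $\gamma\in\Gamma$, are the Fourier coefficients of the measure $\e^{\ii k\cdot x}\chi(k)(P(k)f)(x)\,\dd S(k)$ on $\R^d/\Gamma^*$. This measure is nonzero for some $x$, so $\phi\neq0$.
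\end{proof}

\appendix
\section{Sheets and wave packets}\label{sec:app}

The facts below are known in various forms. See \cite{Wi,DKS} for the first lemma, and \cite{AK,BS,GJS,Sa} for the last. We give proofs which cover all our models, including rough coefficients and the wave equation.

In the discrete case we put $\mathcal{B}=(0,2\pi)^d$ and $\mathfrak{h}=\C^\nu$. In the continuous case, $\mathcal{B}$ is as in Section~\ref{subsec:bands} and $\mathfrak{h}=L^2(\T,\rho\,\dd x)$. The inverse Floquet transform is
\[
(\mathcal{I}u)(x)=|\mathcal{B}|^{-1/2}\int_{\mathcal{B}}\e^{\ii k\cdot x}u(k,x)\,\dd k,
\]
where in the discrete case $x\in\Z^d$ and $u$ does not depend on $x$. It is unitary from $L^2(\mathcal{B};\mathfrak{h})$ onto the state space, and intertwines the fiber operators with $A$ or $H$. We write $\hat\psi=\mathcal{I}^{-1}\psi$.

\subsection{Sheets}

\begin{lemma}\label{lem:sheets}
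There are countably many sheets, with domains $U_j$ and projections $P_j$, such that for a.e.\ $k\in\mathcal{B}$, the $P_j(k)$ with $U_j\ni k$ are exactly the eigenprojections of the fiber operator, each listed once.
\end{lemma}

\begin{proof}
Let $M(k)$ be a real analytic family of normal $m\times m$ matrices on a connected open set. The Hankel matrix $(\tr M(k)^{i+j})_{0\leq i,j<m}$ equals $W^TNW$, where $W$ is the rectangular Vandermonde matrix of the distinct eigenvalues and $N$ is the diagonal matrix of their multiplicities. Its rank is thus the number of distinct eigenvalues. By considering minors, we see that this number is maximal on an open set of full measure. Near a point of this set no eigenvalue can split. So each eigenprojection $P(k)$ is given there by a Riesz integral over a fixed circle. It is analytic, and so is the eigenvalue $\tr(MP)/\tr P$.

In the discrete case we take $M(k)=A(k)$, and exhaust this open set, up to a null set, by small disjoint balls. For a quantum walk we also choose a logarithm of each eigenvalue on each ball.

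In the continuous case, $H(k)$ is an analytic family with constant domain and compact resolvent. Let $E_1\leq E_2\leq\dots$ be its eigenvalues, which are continuous in $k$. Given $n$ and $k_0$, pick $\lambda>E_n(k_0)$ outside $\sigma(H(k_0))$. Near $k_0$ the spectral projection below $\lambda$ is analytic and of finite rank, and the first paragraph applies to the restriction of $H(k)$ to its range. So there is an open set of full measure on which $E_n$ and its eigenprojection are analytic, and over which the graph of $E_n$ is open in $\Sigma$. For $n\geq2$ we remove from it the closed set $\{E_n=E_{n-1}\}$. We then exhaust what remains by disjoint balls, up to a null set.
\end{proof}

\subsection{Wave packets}
A \emph{wave packet} is a state of the form
\begin{equation}\label{eq:packet}
\psi=\mathcal{I}u,\qquad u(k)=\chi(k)P_j(k)f,\qquad\chi\in C_c^\infty(U_j),\quad f\in\mathfrak{h}.
\end{equation}
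Its evolution is $\psi_t=\mathcal{I}(\e^{-\ii t\omega_j}u)$.

\begin{lemma}\label{lem:packets}
If $U_j'\subset U_j$ are open subsets of full measure, then the packets with $\chi\in C_c^\infty(U_j')$ span a dense subspace. In the continuous case, the map $k\mapsto u(k,\cdot)$ is smooth with values in $C^1(\T)$.
\end{lemma}

\begin{proof}
If $\varphi$ is orthogonal to these packets, then $P_j\hat\varphi=0$ a.e.\ on $U_j$ for each $j$. So $\varphi=0$ by Lemma~\ref{lem:sheets}. For the second claim, we write the eigenvalue equation as
\[
u(k)=\bigl((D+k)^2+1\bigr)^{-1}\bigl(1+E_j(k)\rho-V\bigr)u(k).
\]
For $1<p<\infty$, this resolvent is bounded from $L^p(\T)$ to $W^{2,p}(\T)$ and depends smoothly on $k\in\R^d$. So if $u$ is smooth with values in $L^p$, it is smooth with values in $W^{2,p}$. Starting from $p=2$ and using the Sobolev embedding, we reach some $p>d$ in finitely many steps. Then $W^{2,p}(\T)\subset C^1(\T)$.
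\end{proof}

\begin{lemma}\label{lem:limit}
For the evolutions of Sections~\ref{sec:discrete} and \ref{sec:epi}, and for any unit vector $\psi$, the vector $X_t/t$ converges in law to the measure \eqref{eq:mu}.
\end{lemma}

\begin{proof}
Fix $\xi\in\R^d$. Let $M_\xi$ be the unitary operator with fibers $\sum_j\mathbf{1}_{U_j}(k)\e^{\ii\xi\cdot\nabla\omega_j(k)}P_j(k)$. If $\psi$ is a packet and $t$ is large, a change of variables shows that $\e^{\ii\xi\cdot x/t}\psi_t$ has the Floquet transform
\[
\e^{-\ii t\omega_j(k-\xi/t)}u(k-\xi/t)=\e^{-\ii t\omega_j(k)}\e^{\ii\xi\cdot\nabla\omega_j(k)}u(k)+O(t^{-1}),
\]
with an error in $L^2(\mathcal{B};\mathfrak{h})$. Hence $\norm{\e^{\ii\xi\cdot x/t}\psi_t-(M_\xi\psi)_t}\to0$. By linearity and density, this holds for every $\psi$. So the characteristic function of $X_t/t$ satisfies
\[
\langle\psi_t,\e^{\ii\xi\cdot x/t}\psi_t\rangle\longrightarrow\langle\psi,M_\xi\psi\rangle=\int\e^{\ii\xi\cdot v}\,\dd\mu^\psi(v),
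\]
and we conclude by L\'evy's continuity theorem.
\end{proof}

\end{document}
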